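\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,amsmath,amsthm,mathrsfs}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Lop}{\mathscr L}
\newcommand{\calU}{\mathcal U}
\newcommand{\calZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ind}{\mathbf 1}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defin}[theo]{Definition}
\newtheorem{prob}[theo]{Problem}
\newtheorem{Assum}{Assumption}

\title{The boundary Harnack principle for kinetic\\ Fokker--Planck equations in Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a scale-invariant boundary Harnack principle for kinetic Fokker--Planck equations with bounded measurable coefficients and an absorbing Lipschitz wall. It holds when the ellipticity ratio $\Lambda$ and the Lipschitz constant $L$ satisfy $(\Lambda-1)L^2<1$. In dimension at least three it fails when $(\Lambda-1)L^2>1$. The positive result covers all measurable coefficients in $C^1$ domains, and Langevin dynamics in all Lipschitz domains. The comparison is local, and is valid up to the incoming boundary, where solutions vanish to infinite order. We deduce that quotients of solutions are H\"older continuous at grazing points, a Liouville theorem, and that convergence of Langevin dynamics to a quasi-stationary distribution in total variation implies locally uniform convergence of the relative density up to the wall. The proof combines upper and lower bounds in terms of the action of paths, both with sharp constants, with a deterministic procedure for improving paths.
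\end{abstract}

\section{Introduction}

For a uniformly elliptic diffusion killed at the boundary of a Lipschitz domain, all positive solutions of the forward equation which vanish on a piece of the boundary do so at the same rate. This is the boundary Harnack principle. For operators in divergence form it requires no regularity of the coefficients, and no relation between their ellipticity and the Lipschitz constant \cite{CFMS,FSY}. We study the corresponding question for a particle whose velocity diffuses, and which is killed when its position reaches a wall.

The question is central to the long-time behaviour of such a particle. Tough \cite{Tough}, building on the criterion of Champagnat and Villemonais \cite{CV}, obtained $L^\infty$-convergence to a quasi-stationary distribution (QSD) from a comparison of the killed law with the QSD up to the boundary. He proved this comparison for several degenerate processes, among them Langevin dynamics on an interval, for which Ramil \cite{Ramil} found explicit two-sided estimates. As Tough points out, the resulting boundary Harnack inequality has a restriction: it compares only those solutions which are globally the law of the killed process. A boundary Harnack principle in the usual sense should compare local solutions.

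The equation in question is
\begin{equation}\label{eq:forward}
\partial_tf+v\cdot\nabla_xf=\nabla_v\cdot(A\nabla_vf)+b\cdot\nabla_vf,\qquad (t,x,v)\in\R\times\R^d\times\R^d.
\end{equation}
Absorption means that $f$ vanishes on the \emph{incoming} part of the wall, where $v$ points into the domain. Nothing is prescribed on the \emph{outgoing} part. The two parts meet at the \emph{grazing} set. We write $x=(x',x_d)$ and work under the following hypotheses.

\renewcommand{\theAssum}{S}
\begin{Assum}[Standing assumption]\label{as:S}
The coefficients are measurable functions of $(t,x,v)$, with $A$ symmetric, $I\le A\le\Lambda I$ and $|b|\le b_0$. The wall is the graph $x_d=\phi(t,x')$ of a Lipschitz function satisfying $|\nabla_{x'}\phi|\le L$.
\end{Assum}

The lower bound on $A$ can always be normalised by dilating $(x,v)$, which does not change $L$. Thus $\Lambda$ is the ellipticity ratio.

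The interior theory of \eqref{eq:forward} at this level of generality is well developed \cite{PP,GIMV,GI,GM}. For smooth walls, Silvestre \cite{Sil} and Zhu \cite{Zhu} showed that solutions are H\"older continuous up to the wall and vanish to infinite order on its incoming part. Comparison principles were proved by Nystr\"om and Polidoro \cite{NP}, and by Litsg\aa rd and Nystr\"om \cite{LN}, for boundaries of the form $v_d=\psi(t,x,v')$. These are non-characteristic, and do not include walls.

To our knowledge, the only local comparison theorem at a wall is the recent one of Kim and Weidner \cite{KW}, which builds on \cite{KW0}. They assume that the coefficients are at least H\"older continuous and that the wall is smooth. They then find the optimal regularity of the quotient of two solutions outside the incoming layer $\{\mathrm{dist}(x,\text{wall})\le(v\cdot n)^3\}$, where $n$ is the inward normal. They observe that in their setting, which admits source terms, quotients can be unbounded in this layer. Following a question in \cite[Remark 1.5]{NP}, they propose the study of Lipschitz walls.

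We treat measurable coefficients and Lipschitz walls together. We also include the incoming layer. This is possible because we allow no source term and work in cylinders centred at nearly grazing velocities. Unlike in the elliptic theory, the answer depends on a relation between the coefficients and the wall.

\renewcommand{\theAssum}{SC}
\begin{Assum}[Subcriticality]\label{as:SC}
We have $(\Lambda-1)L^2<1$.
\end{Assum}

Our results are the following.
\begin{enumerate}
\item Theorem \ref{th:BHP} is a local, scale-invariant boundary Harnack inequality under Assumption \ref{as:SC}. By Corollary \ref{cor:fixed}, it applies to all measurable coefficients in $C^1$ domains, and to continuous $A(t,x)$ in all Lipschitz domains.
\item Theorem \ref{th:holder} gives H\"older continuity of quotients at grazing points. Corollary \ref{cor:liouville} is the associated Liouville theorem.
\item Theorem \ref{th:sharp} shows that the inequality fails if $d\ge3$ and $(\Lambda-1)L^2>1$.
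\item Proposition \ref{pr:carleson} shows that the Carleson estimate fails even for Kolmogorov's equation on a half-line. The normalisation by a supremum in Theorem \ref{th:BHP} therefore cannot be replaced by a value at an interior point.
\item Theorem \ref{th:langevin} concerns Langevin dynamics in a Lipschitz domain, possibly unbounded. It turns any rate of convergence to a QSD in total variation into the same rate for the relative density, uniformly on bounded sets.
\end{enumerate}

The threshold has a simple explanation. A particle about to hit the wall survives only by changing its velocity quickly, which is exponentially unlikely. A local comparison principle requires that the cheapest such manoeuvres do not carry the velocity far. A face inclined at the angle $\alpha_0=\arctan L$ can be avoided by accelerating either horizontally or along its normal. The Euclidean action of the second manoeuvre is $\sin^2\alpha_0$ times that of the first, while the coefficients can favour the first by a factor $\Lambda$. Assumption \ref{as:SC} says that $\Lambda\sin^2\alpha_0<1$. Efficient manoeuvres then gain upward velocity, and the particle is soon out of danger. In the opposite case, horizontal manoeuvres at widely separated scales can accelerate it along the wall.

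Several of our tools adapt known ideas. Playing rapid decay in thin sets against a lower bound is the principle of the box argument of Bass and Burdzy \cite{BB}; see also \cite{DS}. Our upper bound uses Davies' exponential weights \cite{Davies}. Our lower bound averages $\log g$ against a moving density, as Norris and Stroock \cite{NS} do for parabolic equations. That density rotates in logarithmic time, like the kinetic trajectories of \cite{DMNZ,DN}. The improvement of paths uses Moreau's sweeping process \cite{Moreau}, and the choice of scales in the proof of Theorem \ref{th:holder} follows \cite{FSY}.

\subsection*{Structure of the paper}

Section \ref{s:results} contains the main statements. In Section \ref{s:backward} we reverse time and state four estimates for the backward equation. These are proved in Section \ref{s:proofs1}, and the main results in Section \ref{s:proofs2}. Section \ref{s:langevin} treats Langevin dynamics. Two technical lemmas are proved in the appendix.

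\section{Statement of results}\label{s:results}

\subsection*{Notation, definitions and background}

We write $z=(t,x,v)$ and $Y=\partial_t+v\cdot\nabla_x$. The height above the wall and the domain are
\[
y(z)=y(t,x):=x_d-\phi(t,x'),\qquad D:=\{z:y(z)>0\}.
\]
The function $Yy=v_d-\partial_t\phi-v'\cdot\nabla_{x'}\phi$ is defined almost everywhere and does not depend on $x_d$. The incoming boundary is the part of $\partial D$ where $Yy>0$.

\begin{defin}\label{def:sol}
A solution of \eqref{eq:forward} in an open set is a continuous function $f$, with $\nabla_vf\in L^2_{\rm loc}$, which satisfies the equation in distributions. For $U\subseteq\R^{1+2d}$ open, a solution in $U\cap D$ is \emph{absorbed} if, for every compact $K\subset U$, it is bounded on $K\cap D$ and
\begin{equation}\label{eq:absorbed}
\lim_{\delta\to0}\frac1\delta\int_{K\cap\{0<y<\delta\}}|f|\,(Yy)_+\,dz=0.
\end{equation}
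In a domain with Lipschitz boundary we require this in every graph chart.
\end{defin}

Condition \eqref{eq:absorbed} says that the incoming trace vanishes in $L^1$. It holds, for instance, if $f$ is bounded and tends to zero along the vertical at almost every incoming point.

Let $\bar z\circ z:=(\bar t+t,\bar x+x+t\bar v,\bar v+v)$, and let $B_r$ be the ball of radius $r$ about $0\in\R^d$. For $\bar z\in\partial D$, $r>0$ and $0<\ell\le1$, we define a cylinder and a reference point by
\[
Q_r^\ell:=\bar z\circ\big((-\ell r^2,0)\times B_{\ell r^3}\times B_r\big),\qquad
z_r^\ell:=\bar z\circ\big(-\tfrac12\ell r^2,\tfrac18\ell r^3e_d,0\big).
\]
We omit $\ell$ when $\ell=1$, so that $Q_r$ is the usual kinetic cylinder. Small $\ell$ allows us to localise in $(t,x)$ without localising in $v$. The next condition depends on a parameter $\theta>0$.

\renewcommand{\theAssum}{G}
\begin{Assum}[Nearly grazing velocity at scale $r$]\label{as:G}
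Almost everywhere in $Q_r^\ell$ we have
\[
|\bar v_d-\partial_t\phi-\bar v'\cdot\nabla_{x'}\phi|\le\theta r.
\]
\end{Assum}

For a fixed Lipschitz wall this holds at every scale if $\bar v=0$. For a fixed $C^{1,\alpha}$ wall with $\alpha>1/2$, it holds at all small scales at every grazing point.

\subsection*{The boundary Harnack inequality}

\begin{theo}\label{th:BHP}
Suppose that Assumption \ref{as:SC} holds. There is $\theta=\theta(\Lambda,L)\in(0,\frac1{64}]$ with the following property. Let Assumption \ref{as:G} hold, let $f$ be a bounded absorbed solution in $Q_r^\ell\cap D$, and let $g$ be a non-negative solution there. Then
\begin{equation}\label{eq:BHP}
g(z_r^\ell)\,|f(z)|\le C\,\|f\|_{L^\infty(Q_r^\ell\cap D)}\;g(z)\qquad\text{for all }z\in Q^\ell_{\theta r}\cap D.
\end{equation}
The constant $C$ depends only on $d,\Lambda,L,\ell$ and an upper bound for $rb_0$.
\end{theo}

If $f$ and $g$ are both positive, bounded and absorbed, exchanging them bounds $f/g$ from both sides. A bounded term $cf$ may be added to \eqref{eq:forward}. Indeed, after adjoining a horizontal coordinate with velocity $\tilde v$, the function $e^{\tilde v}f$ solves an equation of the form \eqref{eq:forward} with the same $\Lambda$ and $L$, and with drift $c-1$ in $\tilde v$.

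\begin{cor}\label{cor:fixed}
Let $\Omega\subset\R^d$ be open and let $b$ be locally bounded. In place of Assumption \ref{as:S}, suppose that either
\begin{enumerate}
\item $\partial\Omega$ is $C^1$, and $A$ is symmetric, measurable, bounded and uniformly elliptic; or
\item $\partial\Omega$ is locally Lipschitz, and $A$ is a continuous, symmetric, positive definite function of $(t,x)$.
\end{enumerate}
For each compact $K\subset(0,\infty)\times\overline\Omega\times\R^d$ there are $C<\infty$ and compact sets $K'\subset(0,\infty)\times\overline\Omega\times\R^d$ and $K''\subset(0,\infty)\times\Omega\times\R^d$ such that
\[
\sup_{K\cap\{x\in\Omega\}}\frac{|f|}g\le C\,\frac{\sup_{K'\cap\{x\in\Omega\}}|f|}{\inf_{K''}g}
\]
for every absorbed solution $f$ and every positive solution $g$ in $(0,\infty)\times\Omega\times\R^d$.
\end{cor}

\subsection*{H\"older continuity of quotients}

\begin{theo}\label{th:holder}
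Suppose that Assumption \ref{as:SC} holds, and that Assumption \ref{as:G} holds with $\ell=1$ and the above $\theta$ for all $r\le r_0$. Let $f,g$ be bounded absorbed solutions in $Q_{r_0}\cap D$ with $g>0$, and put $q:=\|g\|_\infty/g(z_{r_0})$. Then there is $a\in\R$ such that
\[
\sup_{Q_r\cap D}\Big|\frac fg-a\Big|\le C\,\frac{\|f\|_\infty}{g(z_{r_0})}\Big(\frac{qr}{r_0}\Big)^\alpha,\qquad0<r\le\theta r_0.
\]
Here $C$ and $\alpha>0$ depend only on $d,\Lambda,L$ and an upper bound for $r_0b_0$.
\end{theo}

\begin{cor}\label{cor:liouville}
Suppose that Assumption \ref{as:SC} holds, that $b=0$, and that $\phi$ does not depend on $t$. Then any two positive absorbed solutions in $D\cap\{t<0\}$ of at most polynomial growth are proportional.
\end{cor}

\subsection*{Sharpness}

\begin{theo}\label{th:sharp}
Let $d\ge3$ and $(\Lambda-1)L^2>1$. For every $\theta\in(0,\frac1{64}]$ and $C<\infty$, there is an example satisfying Assumptions \ref{as:S} and \ref{as:G} with $r=\ell=1$ for which \eqref{eq:BHP} fails. In this example $\phi$ is piecewise affine and independent of $t$, $A$ is a smooth scalar function times $I$, $b=0$, and $f,g$ are both absorbed and take values in $[0,1]$.
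\end{theo}

In the parabolic theory the Carleson estimate allows one to replace $\|f\|_\infty$ by a value of $f$ when $f\ge0$. This is not possible here.

\begin{prop}\label{pr:carleson}
Let $d=1$, $A=1$, $b=0$, $D=\{x>0\}$ and $\bar z=0$. For each $\theta\in(0,1)$ there are positive, bounded, time-independent absorbed solutions $f_n$ in $D\cap\{|v|<1\}$ such that
\[
\frac{\sup_{Q_\theta\cap D}f_n}{f_n(z)}\longrightarrow\infty\qquad\text{for every }z\in D\cap\{|v|<1\}.
\]
\end{prop}

In particular, the ratio of the supremum of $f_n/f_1$ to its infimum over $Q_\theta\cap D$ is unbounded in $n$. The inequality of \cite{Tough}, whose constant is the same for all pairs of solutions, thus has no verbatim local version.

\begin{prob}
Does Theorem \ref{th:BHP} hold when $(\Lambda-1)L^2=1$? Is Assumption \ref{as:SC} needed when $d=2$?
\end{prob}

We leave these two cases open. When $d=1$ we have $L=0$, so there is no restriction.

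\section{Four estimates for the backward equation}\label{s:backward}

In Sections \ref{s:backward}--\ref{s:proofs2} and the appendix we change $(t,v)$ into $(-t,-v)$, so that paths run forwards in time. After renaming the coefficients, the equation reads
\[
\Lop f:=Yf+\nabla_v\cdot(A\nabla_vf)+b\cdot\nabla_vf=0,
\]
and $(Yy)_-$ replaces $(Yy)_+$ in \eqref{eq:absorbed}.

\subsection*{Interior estimates}

A \emph{subsolution} will mean a locally bounded, lower semicontinuous function $u\ge0$, with $\nabla_vu\in L^2_{\rm loc}$, such that
\begin{equation}\label{eq:sub}
\Lop\Phi(u)\ge\Phi''(u)\,A\nabla_vu\cdot\nabla_vu
\end{equation}
in distributions for every convex non-decreasing $\Phi\in C^2([0,\infty))$. It is then a weak subsolution in the sense of \cite[Definition 1]{GM}. With $\kappa_1=\frac1{80}$ and $\kappa_2=(\frac{19}{3200})^{1/2}$, put
\[
F_r(z):=z\circ\big([0,r^2)\times B_{r^3}\times B_r\big),\qquad F_r^+(z):=F_{\kappa_1r}\big(z\circ(\kappa_2^2r^2,0,0)\big).
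\]
If $z'\in F_r(z)$, then $F_s(z')\subseteq F_{r+s}(z)$. We use the following facts from \cite[Theorem 5 and Proposition 12]{GM}, for functions defined near $\overline{F_r(z)}$. The constants depend on $d$, $\Lambda$ and a bound for $rb_0$.
\begin{itemize}
\item[(I1)] A subsolution satisfies $u(z)^p\le Cr^{-4d-2}\int_{F_r(z)}u^p$ for $p=1,2$.
\item[(I2)] If a subsolution satisfies $u\le M$ in $F_r(z)$, and $u\le(1-\eta)M$ on a proportion $\eta>0$ of $F_r^+(z)$, then $u\le(1-c_\eta)M$ in $F_{\kappa_1r}(z)$, where $c_\eta>0$.
\item[(I3)] A non-negative solution satisfies $\sup_{F_r^+(z)}g\le Cg(z)$.
\end{itemize}
Here (I2) is the weak Harnack inequality for $M-u$. Lower semicontinuity makes the bounds in (I1) and (I2) pointwise. The next two lemmas are proved in the appendix. Extension by zero is used for smooth walls in \cite{Sil}, and Harnack chains of this kind appear in \cite{AEP}.

\begin{lem}\label{lem:ext}
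Let $f$ be an absorbed solution and $g$ a non-negative solution in $U\cap D$. Then $(f-g)_+$, extended by zero, is a subsolution in $U$.
\end{lem}

\begin{lem}\label{lem:chain}
Let $M\ge1$. Let $(t,x(t))$, $t_1\le t\le t_2$, be a Lipschitz curve with $|\dot x|\le V\le M$ and $1/M\le t_2-t_1\le M$, and let $O$ be its $1/M$-neighbourhood. Every non-negative solution in $O\times B_{V+1/M}$ satisfies
\[
g(t_2,x(t_2),v_2)\le C(d,\Lambda,b_0,M)\,g(t_1,x(t_1),v_1)\qquad\text{for }|v_1|,|v_2|\le V.
\]
\end{lem}

\subsection*{Choice of constants}

We now impose Assumption \ref{as:SC}. Let $\hat L:=\sqrt{1+L^2}$, and for large $W$ put
\[
w:=\frac{W-1}{\hat L}-1,\qquad k:=\frac w{w-1}\Big(1-\frac{w^2}{(W+2)^2}\Big)^{1/2}.
\]
As $W\to\infty$ we have $k^2\to L^2/(1+L^2)$. This limit is smaller than $1/\Lambda$ exactly under Assumption \ref{as:SC}. We may therefore fix $W$ with $w\ge2$, and $\eps\in(0,1)$, such that
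\begin{equation}\label{eq:gamma}
\gamma:=(1+\eps)^3\Lambda(k+\eps)^2<1.
\end{equation}
We then set
\[
v_*:=We_d,\quad W':=5+L(W+2),\quad R:=100\Big(W+\frac{W'}\eps\Big),\quad N:=\frac{W+2}\ell,\quad T:=\frac1{4NR}.
\]

In the rest of this section and in Section \ref{s:proofs1}, we assume that $\phi(0,0)=0$ and $|\partial_t\phi|\le1$. Consequently
\begin{equation}\label{eq:cone}
y(t+\tau,x+\tau v_*+\xi)\ge y(t,x)+\hat L\big((w+1)\tau-|\xi|\big)\qquad\text{for }\tau\ge0,\ \xi\in\R^d.
\end{equation}
We define
\begin{gather*}
\calU:=(0,\ell R^2)\times B_{\ell R^3}\times B_R,\qquad z^*:=\big(\tfrac12\ell R^2,\tfrac18\ell R^3e_d,0\big),\\
\calZ:=\{z\in\calU\cap D:\ |v-v_*|+N(t+|x|)\le W+2\}.
\end{gather*}
On $\calZ$ we have $t+|x|\le\ell$ and $|v|\le2W+2$. Constants $C$, and a sufficiently small $h_0\in(0,\frac12)$, depend only on $d,\Lambda,L,b_0,\ell$. A further parameter $\beta$ will appear, and dependence on it is always shown by a subscript.

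\subsection*{The estimates}

A \emph{path} from $z_0=(t_0,x_0,v_0)$ is a curve $\omega(s)=(t_0+s,x(s),v(s))$ with $\omega(0)=z_0$, $v\in H^1$ and $\dot x=v$. Its \emph{action} is
\[
J(\omega):=\frac14\int|\dot v|^2\,ds.
\]
A path with constant velocity is a \emph{free flight}. We call a path \emph{complete} if it ends at the first time that $s=T$ or $|v(s)|=R/2$. We call it \emph{$h$-safe} if it has duration $T$ and
\[
|v(s)|\le R/2,\qquad y(\omega(s))\ge s^{3/2}+h\qquad\text{for }0\le s\le T.
\]

\begin{prop}[Upper bound]\label{pr:upper}
Let $u\le1$ be a subsolution in $\calU$, let $z_0\in\calZ$ with $u(z_0)>0$, and let $0<h\le h_0$. There is a complete path $\omega$ from $z_0$ which stays within Euclidean distance $Ch$ of $\{u>0\}$ and satisfies
\[
J(\omega)\le(1+\eps)\Lambda\log\frac1{u(z_0)}+C\log\frac1h.
\]
\end{prop}

\begin{prop}[Lower bound]\label{pr:lower}
Let $g\ge0$ be a solution in $\calU\cap D$ with $g(z^*)=1$, and let $0<h\le h_0$. If $\omega$ is an $h$-safe path from $z_0\in\calZ$, then
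\[
\log\frac1{g(z_0)}\le(1+\eps)J(\omega)+C\log\frac1h.
\]
\end{prop}

The third estimate is deterministic. It says that a path which avoids the wall without bringing its velocity closer to $v_*$ is inefficient, by a factor which outweighs $\Lambda$.

\begin{prop}[Improvement of paths]\label{pr:improve}
For each $\beta\ge1$ there are $\rho_\beta\in(0,\frac1{4\beta}]$ and $C_\beta$ with the following property. Let $0<\rho_0\le\rho_\beta$ and $h=\rho_0^4$, and let $z_0\in\calZ$ satisfy $F_{\rho_0}(z_0)\subseteq D$. Let $\omega$ be a complete path from $z_0$ along which
\begin{equation}\label{eq:bad}
y(\omega(s))\ge-\beta h,\qquad|v(s)-v_*|\ge|v_0-v_*|-3\beta\rho_0-NRs.
\end{equation}
Then there is an $h$-safe path $\tilde\omega$ from $z_0$ with
\[
J(\tilde\omega)\le(1+\eps)(k+\eps)^2J(\omega)+C\log\frac1h+C_\beta.
\]
\end{prop}

The last estimate will pay for the logarithmic errors. For $z\in D$ let
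\[
\rho(z):=\sup\{r>0:F_r(z)\subseteq D\}.
\]

\begin{prop}[Decay in thin sets]\label{pr:thin}
There are $\eta_0,c_0\in(0,1)$, depending only on $d,\Lambda,L,b_0$, with the following property. Let $r\le1$, and let $u$ be a subsolution near $\overline{F_r(z)}$ which vanishes outside $D$ and on $F_r(z)\cap\{\rho\ge\eta_0r\}$. Then $u(z)\le(1-c_0)\sup_{F_r(z)}u$.
\end{prop}

\section{Proof of the results of Section \ref{s:backward}}\label{s:proofs1}

\subsection*{Proof of Proposition \ref{pr:upper}}

Take $\Phi(u)=u^2$ in \eqref{eq:sub} and test with $\psi^2$, where $\psi$ is Lipschitz with compact support in $\calU$. Completing the square in $\psi\nabla_vu$ gives
\begin{equation}\label{eq:energy}
\int u^2\,\psi\,Y\psi\le\int u^2\big(\sqrt\Lambda\,|\nabla_v\psi|+b_0|\psi|\big)^2.
\end{equation}

We build $\psi$ from a control problem. For a path starting at time $t_0$ from any point, let
\[
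\Delta(\omega):=\max\Big\{|\omega(0)-z_0|,\ \sup_s\mathrm{dist}\big(\omega(s),\{u>0\}\big)\Big\}.
\]
Let $\Lambda':=(1+\eps)\Lambda$ and $n>0$. For $t_0\le t\le t_0+2T$ define
\[
S(z):=\inf\Big\{\frac{J(\omega)}{\Lambda'}+n\big(\Delta(\omega)-2h\big)_+\Big\},
\]
the infimum being over all such paths which end at $z$. Free flights show that $S=0$ on $F_h(z_0)$.

The function $S$ is locally Lipschitz. In $(x,v)$, this follows by adding to a path an affine function of time in position, and its slope in velocity. Prolonging a path by free flight then gives $S(t+\delta,x,v)\le S(t,x,v)+O(\delta)$ locally. Removing the last $\delta$ units of time from a path moves its endpoint by $O(\delta+\int|\dot v|)$ and saves $\int|\dot v|^2/(4\Lambda')$, the integrals being over the removed part. Young's inequality gives the reverse bound.

Suppose that $u(z)>0$ and that $S$ is differentiable at $z$. Prolonging paths beyond $z$ for a short time, with a constant acceleration $a$, does not change $(\Delta-2h)_+$. Hence $YS+a\cdot\nabla_vS\le|a|^2/(4\Lambda')$ at $z$. Optimising over $a$, we get
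\begin{equation}\label{eq:HJ}
YS+\Lambda'|\nabla_vS|^2\le0\qquad\text{almost everywhere on }\{u>0\}.
\end{equation}

Let $E$ be the set of points with $t_0\le t\le t_0+2T$ at which
\[
t\ge t_0+T\quad\text{or}\quad|x-x_0|\ge RT\quad\text{or}\quad|v|\ge R/2+1.
\]
On this time interval take a smooth cutoff $\chi$ which equals $1$ off $E$, and vanishes unless $t<t_0+2T$, $|x-x_0|<2RT$ and $|v|<R-1$. In \eqref{eq:energy} take
\[
\psi=\chi\,e^{-S+C_1(t-t_0)},
\]
multiplied by a non-decreasing Lipschitz function of time which vanishes for $t\le t_0$ and approximates $\Ind_{\{t>t_0\}}$. The derivative of this last factor contributes a non-negative term on the left, which we drop. By \eqref{eq:HJ} and Young's inequality, a large $C_1=C_1(\eps,\Lambda,b_0)$ yields
\[
\int_{t>t_0}u^2\chi^2e^{-2S}\le C\int_{t>t_0}u^2\big(|\nabla_v\chi|^2+|Y\chi|\big)e^{-2S}\le Ce^{-2\inf_ES}.
\]
By (I1), the left side is at least $C^{-1}h^{4d+2}u(z_0)^2$. Thus
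\[
\inf_ES\le J_0:=\log\frac1{u(z_0)}+C\log\frac1h,
\]
where $C$ does not depend on $n$.

Choose $n=(J_0+1)/h$. We obtain a path ending in $E$ with $J\le\Lambda'(J_0+1)$ and $\Delta\le3h$. The path from $z_0$ with the same acceleration stays within $Ch$ of it. This new path lasts for time at least $T$ or reaches $|v|=R/2$. Otherwise its endpoint would satisfy $t<t_0+T$, $|v|<R/2$ and $|x-x_0|<RT/2$, and the old endpoint could not lie in $E$. Stopping the new path gives the required complete path.\qed

\subsection*{Proof of Proposition \ref{pr:lower}}

Adding a positive constant to $g$ and letting it tend to zero at the end, we may assume $g>0$. By the chain rule \eqref{eq:chainrule}, the function $G:=-\log g$ satisfies $\Lop G=A\nabla_vG\cdot\nabla_vG$.

We average $G$ over a tube around $\omega$, delayed by a free flight of duration $h^2$. At time $t=t_0+h^2+s$, where $0\le s\le T$, put $\sigma:=s+h^2$ and
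\[
\xi:=\frac{x-x(s)-h^2v_0}{\sigma^{3/2}},\qquad p:=\frac{v-v(s)}{\sigma^{1/2}}-\frac32\xi,\qquad
a:=\dot v(s)+\frac{2p-\xi/4}{\sigma^{1/2}}.
\]
Along the flow $\dot x=v$, $\dot v=a$ we have $\sigma\dot\xi=p$ and $\sigma\dot p=-\xi$, which is a rotation. Let $\chi$ be a smooth radial function on $\R^{2d}$ with $\int\chi^2=1$, supported in a ball of small radius $\eta=\eta(L)$. Then $\mu:=\sigma^{-2d}\chi(\xi,p)^2$ is a probability density in $(x,v)$ for each $s$, and
\[
Y\mu+\nabla_v\cdot(a\mu)=0,\qquad\int\big(|a-\dot v(s)|^2+|\nabla_v\log\mu|^2\big)\mu\,dx\,dv\le\frac C\sigma.
\]
On the support of $\mu$ we have $t\le2\ell$, $|x|\le2\ell$, $|v|\le R/2+1$ and
\[
y\ge s^{3/2}+h-Ch^2-\hat L\eta\,\sigma^{3/2}\ge\tfrac14\sigma^{3/2}.
\]
The support is therefore a compact subset of $\calU\cap D$, and we may test the equation for $G$ with $\mu$. Writing $\bar G(s):=\int G\mu\,dx\,dv$, we find
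\begin{align*}
\bar G(T)-\bar G(0)&=\int\Big[A\nabla_vG\cdot\nabla_vG+\big(a-b+A\nabla_v\log\mu\big)\cdot\nabla_vG\Big]\mu\,dz\\
&\ge-\frac14\int\big(|a|+b_0+\sqrt\Lambda\,|\nabla_v\log\mu|\big)^2\mu\,dz
\ \ge\ -(1+\eps)J(\omega)-C\log\frac1h.
\end{align*}

For small $\eta$, the support of $\mu$ at $s=0$ lies in $F^+_{h/\kappa_2}(z_0)$. Since $y(z_0)\ge h$, the closure of $F_{h/\kappa_2}(z_0)$ lies in $D$. Hence (I3) gives $G(z_0)\le\bar G(0)+C$.

Finally, take a point of the support at $s=T$. The straight segment in $(t,x)$ from this point to $z^*$ has velocity within distance $1$ of $Re_d/4$. So $y$ increases along it, starting from at least $T^{3/2}/4$. Lemma \ref{lem:chain} gives $G\le C$ at this point, and hence $\bar G(T)\le C$.\qed

\subsection*{Proof of Proposition \ref{pr:improve}}

Let $s_1\le T$ be the duration of $\omega$. Put
\[
V(s):=v(s)-v_*,\qquad\varrho:=|V(0)|\le W+2,\qquad e(s):=3\beta\rho_0+NRs.
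\]
On $[0,s_1]$ we have $e\le1$ and $\varrho-e\le|V|\le R$.

\medskip\noindent\underline{Step 1}

We construct a curve $U$ on $[0,s_1]$ with $U(0)=V(0)$, $|U|\le W+2$ and $|\dot U|\le k|\dot v|$, such that for each $s$
\begin{equation}\label{eq:step1}
|U-mV|\le(1-m)w+e\qquad\text{for some }m\in[0,1].
\end{equation}
If $\varrho\le w$, take $U$ constant and $m=0$. Otherwise let $\hat V:=V/|V|$, and let $\mathcal C(s)$ be the convex hull of $\overline{B_w}$ and the point $\varrho\hat V(s)$. Its support function in a unit direction $\nu$ is $\max(w,\varrho\hat V\cdot\nu)$. The derivative of $\hat V$ is orthogonal to $\hat V$. So wherever $\varrho\hat V\cdot\nu>w$ we have
\[
\Big|\varrho\,\frac{d\hat V}{ds}\cdot\nu\Big|\le\frac\varrho{\varrho-1}\Big(1-\frac{w^2}{\varrho^2}\Big)^{1/2}|\dot v|\le k|\dot v|.
\]
The Hausdorff distance between $\mathcal C(s)$ and $\mathcal C(s')$ is thus at most $k\int_s^{s'}|\dot v|$ for $s<s'$.

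Start from $V(0)\in\mathcal C(0)$ and project successively onto the sets $\mathcal C(s_i)$ along a partition. Refining the partition and applying the Arzel\`a--Ascoli theorem, we obtain $U(s)\in\mathcal C(s)$ with $|\dot U|\le k|\dot v|$. Write $U=\lambda\varrho\hat V+(1-\lambda)\xi$ with $\lambda\in[0,1]$ and $|\xi|\le w$. Then \eqref{eq:step1} holds with $m=\lambda\min(1,\varrho/|V|)$.

\medskip\noindent\underline{Step 2}

We change time so that the velocity $v_*+U$ almost avoids the wall. Let $m_0:=1/(R+w+1)$. If \eqref{eq:step1} holds with some $m<m_0$, then
\[
|U-m_0V|\le w+m_0R+e=(1-m_0)(w+1)+e.
\]
So for each $s$ there is a largest $m(s)\in[m_0,1]$ satisfying
\begin{equation}\label{eq:step2}
|U-mV|\le(1-m)(w+1)+e.
\end{equation}
The function $m$ is upper semicontinuous. Let $\tau\mapsto s(\tau)$ be the inverse of $s\mapsto\int_0^sm^{-1}$. It is defined on an interval $[0,\tau_1]$ with $\tau_1\ge s_1$, and $s(\tau)\le\tau$. Let $\omega_1$ be the path from $z_0$ with velocity $v_*+U(s(\tau))$, and let $X(\tau)$ be its position. Then
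\[
X(\tau)=x(s(\tau))+(\tau-s(\tau))v_*+\int_0^\tau(U-mV)(s(\tau'))\,d\tau'.
\]
By \eqref{eq:step2}, the integral has norm at most $(w+1)(\tau-s(\tau))+\tau e(\tau)$. Now \eqref{eq:cone} and \eqref{eq:bad} give
\begin{equation}\label{eq:ya}
y(\omega_1(\tau))\ge-\beta h-\hat L\tau e(\tau).
\end{equation}

Let $l(\tau):=\int_0^{s(\tau)}|\dot v|$. The acceleration of $\omega_1$ has norm at most $k\dot l\le\dot l$. Since $m\le1$, we also have $\frac14\int\dot l^2\,d\tau\le J(\omega)$. Comparing $\omega_1$ with free flight and using $F_{\rho_0}(z_0)\subseteq D$, we get
\begin{equation}\label{eq:yb}
y(\omega_1(\tau))\ge\rho_0^3-\hat L\int_0^\tau l\qquad\text{for }\tau<\rho_0^2.
\end{equation}
Put $\eps_1:=\eps/\hat L$. For $\tau<\rho_0^2$ we average \eqref{eq:ya} and \eqref{eq:yb} with weights $1-\eps_1$ and $\eps_1$. For larger $\tau$ we use \eqref{eq:ya} alone. In both cases
\begin{equation}\label{eq:yc}
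y(\omega_1(\tau))+\eps\int_0^\tau l\ge\eps_1\rho_0^3-\eps_1\rho_0\tau-\beta h-\hat L\tau e(\tau).
\end{equation}

\medskip\noindent\underline{Step 3}

We lift $\omega_1$ off the wall. For $H\ge1$, define $\zeta_0$ by $\zeta_0(0)=\dot\zeta_0(0)=0$ and
\[
\ddot\zeta_0(\tau)=\frac{H^3}{\rho_0}\,\Ind_{\{\tau\le\rho_0^2/H^2\}}+H+\frac34(\tau+h^2)^{-1/2}.
\]
Then
\[
\zeta_0(\tau)\ge H\rho_0\tau-\frac{\rho_0^3}H+\frac H2\tau^2+\tau^{3/2}-\frac32h\tau,\qquad
\int_0^T\ddot\zeta_0^2\le6H^4+C\log\frac1h.
\]
Take
\[
H:=\max\{3\hat L\beta+3,\ 2\hat LNR,\ 2/\eps_1,\ W'/T\},
\]
and take $\rho_\beta$ so small that $(\beta+1)\rho_\beta\le\eps_1/2$. Let $\zeta:=\zeta_0+\eps\int_0^\cdot l$. By \eqref{eq:yc}, the path with position $X+\zeta e_d$ satisfies $y\ge\tau^{3/2}+h$.

The increasing function $\dot\zeta$ reaches $W'$ at some time $\tau_2\le\min(T,\tau_1)$. If $\tau_1\ge T$, this is because $HT\ge W'$. If $\tau_1<T$, then $|v(s_1)|=R/2$, so $\eps l(\tau_1)\ge\eps(R/2-2W-2)\ge W'$.

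Let $\tilde\omega$ follow the lifted path until $\tau_2$, and then fly freely until $T$. Its speed is at most $2W+2+W'\le R/2$. After $\tau_2$, the height increases at a rate at least $(W'-2)-1-L(W+2)=2$. Hence $\tilde\omega$ is $h$-safe. Before $\tau_2$ its acceleration has norm at most $(k+\eps)\dot l+\ddot\zeta_0$, and Young's inequality gives the bound on $J(\tilde\omega)$.\qed

\subsection*{Proof of Proposition \ref{pr:thin}}

We shall use only that $\phi$ is continuous and $L$-Lipschitz in $x'$. By Galilean invariance and scaling we may therefore take $z=0$ and $r=1$. Let $M:=\sup_{F_1(0)}u$ and $z_1:=(\kappa_2^2+\kappa_1^2/2,0,0)$. For small $\eta_0$, all the cylinders below lie in $F_1^+(0)$.

If $F_{2\eta_0}(z_1)\subseteq D$, then $\rho\ge\eta_0$ on $F_{\eta_0}(z_1)$. So $u$ vanishes there, and (I2) gives the result.

Otherwise $y(t_2,x_2)\le0$ at some point of $F_{2\eta_0}(z_1)$. Put
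\[
\eta^3:=\frac{\eta_0^3}{2\hat L},\qquad z_3:=\big(t_2-\kappa_1\kappa_2\eta^2,\ x_2-\eta_0^3e_d,\ 0\big).
\]
On the section $t=t_2$ of $\overline{F_\eta(z_3)}$ we have $y\le-\eta_0^3/2$, so $u$ vanishes near this section. Hence $u\Ind_{\{t<t_2\}}$ is a subsolution near $\overline{F_\eta(z_3)}$. It vanishes on $F_\eta^+(z_3)$ and equals $u$ on $F_{\kappa_1\eta}(z_3)$. By (I2), $u\le(1-c)M$ on $F_{\kappa_1\eta}(z_3)$ for a fixed $c>0$. A second application of (I2), in $F_1(0)$, completes the proof.\qed

\section{Proof of the results of Section \ref{s:results}}\label{s:proofs2}

\subsection*{Proof of Theorem \ref{th:BHP}}

Let $\theta$ be the largest power of $2$ with $4(W+2)R\theta\le1$. We move $\bar z$ to the origin by a Galilean transformation, rescale so that $r=R$, and reverse time. The cylinder becomes $\calU$, the reference point becomes $z^*$, and Assumption \ref{as:G} gives $|\partial_t\phi|\le1$ in $\calU$. We extend $\phi$ from $[0,\ell R^2]\times\{|x'|\le\ell R^3\}$ by nearest-point projection, and are then in the setting of Section \ref{s:backward}. We may assume that $|f|\le1$ and $g(z^*)=1$. Since we may replace $f$ by $-f$, it is enough to prove that
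\begin{equation}\label{eq:goal}
f\le Cg\qquad\text{on }\{z\in\calU\cap D:|v|\le1,\ N(t+|x|)\le\tfrac12\}.
\end{equation}

\medskip\noindent\underline{Step 1}

We choose a point at which a weighted quotient is almost maximal. Let $\beta$ be large, to be fixed in Step 3. We may assume that $\rho_\beta^4\le h_0$. For $0<\delta<\rho_\beta$, define on $\calU\cap D$
\[
\tilde\rho:=\min\{\max(\rho,\delta),\rho_\beta\},\qquad\Psi(z):=-|v-v_*|-N(t+|x|)+\beta\tilde\rho(z).
\]
The set $\mathcal R:=\{\Psi\ge-W-\frac32\}$ is contained in $\calZ$, and contains the set in \eqref{eq:goal}. The number
\[
M:=\sup_{\mathcal R}\frac{fe^\Psi}{g+\delta}
\]
is finite, and it suffices to bound it independently of $\delta$.

Suppose that $M>0$. Choose $z_0\in\mathcal R$ such that $M_0:=f(z_0)/(g(z_0)+\delta)$ satisfies $M_0e^{\Psi(z_0)}\ge Me^{-\delta/2}$. Put $\rho_0:=\tilde\rho(z_0)\ge\delta$ and
\[
u:=\big(f-M_0e^{-\rho_0/2}(g+\delta)\big)_+.
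\]
Extended by zero, $u$ is a subsolution in $\calU$ by Lemma \ref{lem:ext}. It satisfies $u\le1$ and
\begin{equation}\label{eq:ulow}
u(z_0)\ge\tfrac14M_0\,\rho_0\,(g(z_0)+\delta).
\end{equation}
If $\Psi(z)\ge\Psi(z_0)+\rho_0$, then $z\in\mathcal R$ and $f/(g+\delta)\le M_0e^{\delta/2-\rho_0}$ at $z$, so $u(z)=0$. Therefore
\begin{equation}\label{eq:support}
\beta\tilde\rho(z)+|v_0-v_*|-|v-v_*|<2\beta\rho_0+N\big(|t-t_0|+|x-x_0|\big)\qquad\text{on }\{u>0\}.
\end{equation}
We shall deduce that
\begin{equation}\label{eq:uup}
u(z_0)\le C_\beta\,\rho_0\,(g(z_0)+\delta).
\end{equation}
Together with \eqref{eq:ulow}, this bounds $M_0$, and hence $M$.

\medskip\noindent\underline{Step 2}

We show that $u(z_0)$ is smaller than a high power of $\rho_0$. Let $a_\beta>0$ be small enough that $4a_\beta\le\beta\rho_\beta$ and $N(R+2)a_\beta\le1$. Suppose that $\beta\rho_0\le a\le a_\beta$. By \eqref{eq:support}, on $\{u>0\}\cap F_a(z_0)$ we have $\tilde\rho<4a/\beta\le\rho_\beta$, and so $\rho<4a/\beta$.

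Proposition \ref{pr:thin}, with radius $a':=4a/(\beta\eta_0)$, now gives
\[
\sup_{F_s(z_0)}u\le(1-c_0)\sup_{F_{s+a'}(z_0)}u\qquad\text{whenever }s+a'\le a.
\]
Consequently
\[
\sup_{F_{a/2}(z_0)}u\le2^{-K_\beta}\sup_{F_a(z_0)}u,\qquad\text{where}\quad2^{-K_\beta}:=(1-c_0)^{\lfloor\beta\eta_0/8\rfloor}.
\]
Iterating from $a=a_\beta$ downwards, we obtain
\begin{equation}\label{eq:poly}
u(z_0)\le C_\beta\,\rho_0^{K_\beta},\qquad\text{with }K_\beta\to\infty\text{ as }\beta\to\infty.
\end{equation}
(This is trivial if $\beta\rho_0>a_\beta$.) If $\rho_0=\delta$, then \eqref{eq:uup} follows as soon as $K_\beta\ge2$.

\medskip\noindent\underline{Step 3}

Suppose instead that $\rho_0>\delta$. Then $\rho_0\le\rho(z_0)$, so $F_{\rho_0}(z_0)\subseteq D$. Apply Proposition \ref{pr:upper} with $h=\rho_0^4$. The resulting path stays within $Ch$ of $\{u>0\}$, where $y>0$ and \eqref{eq:support} holds. It therefore satisfies \eqref{eq:bad}, provided that $\beta$ exceeds a constant. We improve it by Proposition \ref{pr:improve}, and apply Proposition \ref{pr:lower} to the improved path. By the definition \eqref{eq:gamma} of $\gamma$, the result is
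\[
\log\frac1{g(z_0)}\le\gamma\log\frac1{u(z_0)}+C_2\log\frac1{\rho_0}+C_\beta,
\]
where $C_2$ does not depend on $\beta$. Combining this with \eqref{eq:poly},
\[
u(z_0)=u(z_0)^\gamma\,u(z_0)^{1-\gamma}\le C_\beta\,g(z_0)\,\rho_0^{(1-\gamma)K_\beta-C_2}.
\]
Since $\gamma<1$, we can fix $\beta$ so large that the exponent is at least $1$. This proves \eqref{eq:uup}.\qed

\subsection*{Proof of Corollary \ref{cor:fixed}}

We use the original direction of time. The estimate is trivial on compact subsets of the interior. By compactness, it is enough to prove it for $(t,x)$ near a given point $(t_1,\bar x)$ with $\bar x\in\partial\Omega$.

In the first case, we take a chart in which the normal at $\bar x$ is vertical. Then $L$ is as small as we wish near $\bar x$.

In the second case, we apply one linear map to both $x$ and $v$ so that $A(t_1,\bar x)=I$. The domain remains a Lipschitz epigraph, with the image of the old vertical as its vertical direction, because a linear image of a cone contains a cone. The height $y$ is multiplied by a constant, so \eqref{eq:absorbed} is preserved. The ellipticity ratio is now as close to $1$ as we wish near $(t_1,\bar x)$.

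In both cases Assumption \ref{as:SC} holds locally in $(t,x)$, for all velocities. We take $\bar v=0$, so that Assumption \ref{as:G} holds at every scale. We choose $r$ so that $B_{\theta r}$ contains all the velocities in $K$, then $\ell$ small, and then $\bar t$ slightly larger than $t_1$. Theorem \ref{th:BHP} gives the estimate.\qed

\subsection*{Proof of Theorem \ref{th:holder}}

We move $\bar z$ to the origin, rescale so that $r_0=1$, and reverse time. We keep the names $Q_r$ and $z_r$, so that now $Q_r=(0,r^2)\times B_{r^3}\times B_r$ and $z_r=(r^2/2,r^3e_d/8,0)$. Extend $g$ by zero, and put
\[
M(r):=\sup_{Q_r}g,\qquad m(r):=g(z_r).
\]

\medskip\noindent\underline{Step 1}

The segment from $z_{r/2}$ to $z_r$ has speed $7r/24$ and height at least $r^3/128$. By Lemma \ref{lem:chain} and scaling, there is $p>0$ such that
\begin{equation}\label{eq:mlow}
m(r/2)\ge2^{-p}m(r)\qquad\text{for }r\le1.
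\end{equation}

\medskip\noindent\underline{Step 2}

We claim that there are $n\in\mathbb N$ and $C$ such that, for $r\le2^{-n}$,
\begin{equation}\label{eq:record}
M(2^ir)\le2^{(p+1)i}M(r)\ \text{ for }1\le i\le n\quad\Longrightarrow\quad M(r)\le Cm(r).
\end{equation}
Rescale so that $r=1$ and $M(1)=1$. Let $K$ be a large power of $2$, and let $a$ be the supremum of $g$ over $Q_K\cap\{2<t<3\}$. By Lemma \ref{lem:ext}, $u:=(g-a)_+\Ind_{\{t<3\}}$ is a subsolution in $Q_K$. It vanishes for $t>2$. With $\bar r:=2/\kappa_2$, (I2) gives
\[
\sup_{Q_s}u\le(1-c)\sup_{Q_{s+\bar r}}u\qquad\text{for }s+\bar r\le K.
\]
Hence $1-a\le(1-c)^{\lfloor(K-1)/\bar r\rfloor}K^{p+1}$. We fix $K$ so that the right side is at most $\frac14$.

There is thus a point $z\in Q_K$ with $2<t<3$ and $g(z)\ge\frac12$. By (I1), $\int_{F_1(z)}g\ge C^{-1}$. On $F_1(z)$ we have $g\le(2K)^{p+1}$, and the part of $F_1(z)$ where $0<y<\eta$ has measure $O(\eta)$. So for a fixed small $\eta$, there is $\tilde z\in F_1(z)$ with $y(\tilde z)\ge\eta$ and $g(\tilde z)\ge\eta$.

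Join $z_1$ to $\tilde z$ by the curve in $(t,x)$ along which $x'$ and $y$ are affine in $t$. Its height is at least $\min(\eta,\frac1{16})$. By Assumption \ref{as:G} at scale $2K$, its speed is at most $CK^3$. If $2^n$ is large compared with $K^3$, Lemma \ref{lem:chain} applies inside $Q_{2^n}\cap D$ and gives $m(1)\ge C^{-1}$. This proves \eqref{eq:record}.

\medskip\noindent\underline{Step 3}

Let $q_j:=M(2^{-j})/m(2^{-j})$, so that $q_0=q\ge1$. For $j<n$, \eqref{eq:mlow} gives $q_j\le2^{pn}q$. For $j\ge n$, either \eqref{eq:record} gives $q_j\le C$, or its hypothesis fails for some $i$. In the latter case \eqref{eq:mlow} gives $q_j\le2^{-i}q_{j-i}$. By induction,
\begin{equation}\label{eq:doubling}
q_j\le C\max(1,2^{-j}q)\qquad\text{for all }j\ge0.
\end{equation}

\medskip\noindent\underline{Step 4}

Theorem \ref{th:BHP} gives $|f|/g\le C\|f\|_\infty/g(z_1)$ on $Q_\theta\cap D$. Let $r\le\min(\theta,1/q)$ be dyadic, and let $a_-$ and $a_+$ be the infimum and supremum of $f/g$ on $Q_r\cap D$. One of the non-negative solutions $f-a_-g$ and $a_+g-f$, call it $G$, satisfies $G(z_r)\ge\frac12(a_+-a_-)m(r)$. Apply Theorem \ref{th:BHP} to the pair $(g,G)$ and use \eqref{eq:doubling}. We get $G/g\ge(a_+-a_-)/C$ on $Q_{\theta r}\cap D$. The oscillation of $f/g$ therefore decreases by a fixed factor from $Q_r$ to $Q_{\theta r}$, and iteration proves the theorem.\qed

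\subsection*{Proof of Corollary \ref{cor:liouville}}

Let $f$ and $g$ be the two solutions. Take $\bar t=0$ and $\bar v=0$, so that Assumption \ref{as:G} holds at every scale. We use the notation of the previous proof. Increase $p$ so that $M(r)=O(r^p)$ as $r\to\infty$. Then $r^{-p-1}M(r)\to0$, so the hypothesis in \eqref{eq:record} holds for arbitrarily large dyadic $r$. Applying \eqref{eq:doubling} from these scales, we get $M(r)\le Cm(r)$ for all dyadic $r$. The same is true for $f$.

Theorem \ref{th:BHP} for the pair $(g,f)$, evaluated at one fixed point, now shows that $f(z_r)/g(z_r)$ stays bounded as $r\to\infty$. So does $\sup_{Q_r}f/g(z_r)$. Letting $r_0\to\infty$ in Theorem \ref{th:holder}, we conclude that $f/g$ is constant.\qed

\subsection*{Proof of Theorem \ref{th:sharp}}

We work with the backward equation, in the frame moving with velocity $\bar v$. Fix $L_1<L$ with $\Lambda L_1^2>1+L_1^2$, and put
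\[
p_j^0:=(-1)^jL_1e_1,\qquad\nu_j:=p_j^0+e_d.
\]
Since $d\ge3$, the vector $e_2$ is orthogonal to every $\nu_j$. By the choice of $L_1$, there is $\eta>0$ such that
\begin{equation}\label{eq:snell}
2\Lambda\,\nu\cdot p-\Lambda|p|^2>|\nu|^2\qquad\text{whenever }|\nu-\nu_j|\le\eta\text{ and }|p-p_j^0|\le2\eta.
\end{equation}

\medskip\noindent\underline{Step 1}

We construct a path which zigzags in the direction $e_1$ while accelerating in the direction $e_2$. For large $q$, small $\delta$ and $m\in\mathbb N$, let $t_j:=q^j$ for $0\le j\le m$, and
\[
\lambda(t):=\delta\sum_{j=1}^m\frac{(t_j-t)_+}{t_j^2}\,\nu_j.
\]
This does not vanish on $(t_0,t_m)$. On $(t_{j-1},t_j)$ we have
\[
\lambda(t)=\frac\delta{t_j}\Big[\Big(1-\frac t{t_j}\Big)\nu_j+O(q^{-1})\Big],
\]
uniformly in $j,m,\delta$. Define a path $(x^\circ,v^\circ)$, starting from $(0,0)$ at time $t_0$, by
\[
\dot v^\circ(t):=\begin{cases}\dfrac{2\Lambda\delta}{t_j}\Big(1-\dfrac t{t_j}\Big)p_j,&t_{j-1}<t<(1-q^{-1/2})t_j,\\[2mm]
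2\Lambda\lambda(t),&(1-q^{-1/2})t_j<t<t_j.\end{cases}
\]
The increments of $v^\circ$ over these two intervals are $\Lambda\delta(1+O(q^{-1}))p_j$ and $O(\delta/q)$. For $q$ large, independently of $\delta$ and $m$, we can therefore choose $p_j$ with $|p_j-p_j^0|\le2\eta$ such that
\[
v^\circ(t_j)-v^\circ(t_{j-1})=\Lambda\delta\,(p_j^0+\eta e_2).
\]
For $q$ large we also have
\begin{equation}\label{eq:calib}
\lambda\cdot\dot v^\circ-\frac{|\dot v^\circ|^2}{4\Lambda}>|\lambda|^2\qquad\text{almost everywhere on }(t_0,t_m).
\end{equation}
This follows from \eqref{eq:snell} on the first interval, and from $\Lambda>1$ on the second.

The signs of the $p_j^0$ alternate, so $|\nu_j\cdot v^\circ(t)|\le C\delta$ for all $j$ and $t$, with $C$ independent of $m$. We fix $\delta$ with $C\delta\le\theta/4$, and then $m$ with $|v^\circ(t_m)|>1$. Put $J^\circ:=\int|\dot v^\circ|^2/(4\Lambda)$.

\medskip\noindent\underline{Step 2}

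We choose a wall and a coefficient which favour this path. For large $n$, let $D_n$ be the set where
\[
\nu_j\cdot\big(x-x^\circ(t_j)\big)>-\theta\,\Big|t-t_j+\frac{x_2-x_2^\circ(t_j)}n\Big|\qquad\text{for all }1\le j\le m.
\]
This is the epigraph of a piecewise affine function $\phi$, with $|\partial_t\phi|\le\theta$ and $|\nabla_{x'}\phi|^2\le L_1^2+\theta^2/n^2\le L^2$. It depends on $(t,x_2)$ only through $x_2+nt$. It is therefore a fixed wall, seen from a frame moving with velocity $ne_2$.

If $n\ge2\max|v^\circ|$, the right side above is at most $-\frac\theta2|t-t_j|$ along our path, while the left side is at least $-\frac\theta4|t-t_j|$. So the path starts in $D_n$ and stays in $\overline{D_n}$.

Let $a_n(t,v)\in[1,\Lambda]$ be smooth, equal to $\Lambda$ on the graph of $v^\circ$, and equal to $1$ outside the $1/n$-neighbourhood of that graph. For paths on $[t_0,t_m]$ starting from $(0,0)$, put
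\[
I_n(v):=\int_{t_0}^{t_m}\frac{|\dot v|^2}{4a_n(t,v)}\,dt,
\]
so that $I_n(v^\circ)=J^\circ$. Let $J_n$ be the infimum of $I_n$ over those paths which stay in $\overline{D_n}\cap\{|v|\le1\}$. We claim that $J_n>J^\circ$ for all large $n$.

Suppose not. Along a subsequence there are then such paths with $\limsup I_n\le J^\circ$. Passing to a further subsequence, their velocities converge uniformly, and weakly in $H^1$, to some $v$ with $|v|\le1$. The limit path satisfies $\nu_j\cdot(x(t_j)-x^\circ(t_j))\ge0$ for each $j$. Hence
\[
\int_{t_0}^{t_m}\lambda\cdot(\dot v-\dot v^\circ)\,dt=\delta\sum_jt_j^{-2}\,\nu_j\cdot\big(x(t_j)-x^\circ(t_j)\big)\ge0.
\]
The relatively open set $O:=\{t:v(t)\ne v^\circ(t)\}$ contains $t_m$, and $\dot v=\dot v^\circ$ almost everywhere off $O$. On each compact subset of $O$, the coefficient eventually equals $1$ along the approximating paths. Everywhere it is at most $\Lambda$. Weak lower semicontinuity gives
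\[
J^\circ\ge\int_O\frac{|\dot v|^2}4+\int_{O^c}\frac{|\dot v^\circ|^2}{4\Lambda}.
\]
Using \eqref{eq:calib} for the strict inequality, we reach the contradiction
\[
0\ge\int_O\Big(\frac{|\dot v|^2}4-\frac{|\dot v^\circ|^2}{4\Lambda}-\lambda\cdot(\dot v-\dot v^\circ)\Big)>\int_O\Big|\frac{\dot v}2-\lambda\Big|^2\ge0.
\]
We fix $n$ with $J_n>J^\circ$.

\medskip\noindent\underline{Step 3}

We shrink $(t,x)$ by a small factor $\sigma$, leaving $v$ unchanged. We then translate vertically by $O(\sigma)$ so that the origin lies on the wall. The bounds on $\phi$ are unaffected. Let $D$ be the resulting domain, and let $z_\sigma$ be the image of $(t_0,0,0)$. For small $\sigma$, this point lies in the time-reversed cylinder of radius $\theta$.

Let $A:=a_n(t/\sigma,v)I$, and consider the diffusion generated by $\Lop$, killed on leaving $D$. Let $f(z)$ be the probability that, started from $z$, it reaches $\{|v|=1\}$ alive before time $1$. Let $g(z)$ be the probability that it stays alive with $|v|<1$ until time $1$.

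By the Markov property and H\"ormander's theorem \cite{Hor}, $f$ and $g$ are smooth solutions in $D\cap\{t<1,|v|<1\}$. They are absorbed: a particle started just above a face of the wall, with $Yy<0$, is killed at once with probability close to $1$. For small $\sigma$ we have $A=I$ for $t\ge\frac12$, and $y(t,e_d/8)\ge\frac18-\theta$ for $0\le t\le1$. Hence $g(\frac12,\frac18e_d,0)$ is bounded below independently of $\sigma$.

In the unshrunk time variable, the velocity solves
\[
dV=\sigma\nabla_va_n(t,V)\,dt+\sqrt{2\sigma a_n(t,V)}\,dB_t.
\]
As $\sigma\to0$ it satisfies the large deviation principle in the uniform topology, with speed $1/\sigma$ and rate function $I_n$ \cite[Chapter 5]{FW}. The upper bound gives
\[
\limsup_{\sigma\to0}\sigma\log g(z_\sigma)\le-J_n.
\]
The paths which stay in $D_n$ and satisfy $|v(t_m)|>1$ form an open set. It contains $v^\circ+\eta'(t-t_0)e_d$ for all small $\eta'>0$. The lower bound therefore gives
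\[
\liminf_{\sigma\to0}\sigma\log f(z_\sigma)\ge-J^\circ.
\]
Thus $f(z_\sigma)/g(z_\sigma)\to\infty$, and \eqref{eq:BHP} fails for small $\sigma$.\qed

\subsection*{Proof of Proposition \ref{pr:carleson}}

We again use the backward equation. Let $V$ be a Brownian motion with generator $\partial_v^2$, let $dX=V\,dt$, and kill the process when $X=0$. Let $f_n(x,v)$ be the probability that $V$ leaves $(-1,1)$ through $1$ before killing, and that $X<1/n$ at that time. This is positive and, as in the previous proof, it is an absorbed solution.

For $0<a<1$, let $\pi_n(a)>0$ be the probability that $V$, started from $a$, hits $1$ before $0$, with $\int V\,dt<1/n$ up to that time. Then
\[
\lim_{x\downarrow0}f_n(x,\theta/2)\ge\pi_n(\theta/2).
\]

If $x\ge1/n$, the event defining $f_n(x,v)$ forces $V$ to visit $(-\infty,0]$. After its last such visit, $V$ passes from $\theta/4$ to $1$ with $\int V\,dt<1/n$. The expected number of upcrossings of $[0,\theta/4]$ before $V$ leaves $(-1,1)$ is bounded. The strong Markov property therefore gives $f_n(x,v)\le C_\theta\,\pi_n(\theta/4)$.

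Finally, $\pi_n(\theta/4)/\pi_n(\theta/2)$ is at most the probability that $V$ passes from $\theta/4$ to $\theta/2$ before hitting $0$, with $\int V\,dt<1/n$. This tends to zero.\qed

\section{Langevin dynamics in Lipschitz domains}\label{s:langevin}

Let $\Omega\subset\R^d$ be a connected open set with locally Lipschitz boundary. It need not be bounded. Consider the process $Z=(X,V)$ given by
\[
dX_t=V_t\,dt,\qquad dV_t=F(X_t)\,dt-\gamma_0V_t\,dt+\sqrt{2A(X_t)}\,dB_t.
\]
Here $\gamma_0\in\R$, the coefficients $F$ and $A$ are smooth on $\R^d$, and $A$ is symmetric and positive definite. We assume that the process does not explode. We kill it at the exit time $\tau_\partial$ of $X$ from $\Omega$, and write $P_t$ for the killed semigroup. A QSD is a probability measure $\pi$ on $\Omega\times\R^d$ such that $\pi P_t=\lambda^t\pi$ for some $\lambda>0$. Conditions for existence, and for convergence in total variation, are given in \cite{LRR,GNW}.

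\begin{theo}\label{th:langevin}
Let $\pi$ be a QSD, let $K\subset\Omega\times\R^d$ be a bounded Borel set, and let $t>0$. There is $C<\infty$ such that
\begin{equation}\label{eq:dom}
P_t(z,\cdot\cap K)\le C\pi(\cdot)\qquad\text{for all }z\in\Omega\times\R^d.
\end{equation}
Moreover, there is $C_K<\infty$ such that, for every initial law $\mu$, the conditional laws $\mu_s:=\mathbb P_\mu(Z_s\in\cdot\mid\tau_\partial>s)$ satisfy
\[
\Big\|\frac{d\mu_{s+1}}{d\pi}-1\Big\|_{L^\infty(K)}\le C_K\|\mu_s-\pi\|_{\rm TV}\qquad\text{whenever }\|\mu_s-\pi\|_{\rm TV}\le\frac\lambda2.
\]
\end{theo}

The set $K$ may reach the wall. Inequality \eqref{eq:dom} is a local form of the domination by the QSD obtained in \cite{Tough}, and it needs no Dobrushin condition.

\subsection*{Proof of Theorem \ref{th:langevin}}

Fix an initial law $\mu$. By H\"ormander's theorem, $\mu P_t$ has a density $u$ which is smooth on $(0,\infty)\times\Omega\times\R^d$. It is dominated by the smooth density of the process without killing, so it is locally bounded up to the wall. The function $f:=e^{-d\gamma_0t}u$ solves \eqref{eq:forward} with $b=\gamma_0v-F$.

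We check that $f$ is absorbed. Let $\mathcal G$ be the space-time generator, and let $\varphi\ge0$ be smooth with compact support in a graph chart and in $\{t>0\}$. Dynkin's formula gives
\[
\int u\,\mathcal G\varphi=\mathbb E_\mu\big[\varphi(\tau_\partial,Z_{\tau_\partial});\ \tau_\partial<\infty\big]\ge0.
\]
Testing the interior equation with $\varphi\min(1,y/\delta)$ gives
\[
\lim_{\delta\to0}\frac1\delta\int_{\{0<y<\delta\}}u\,\varphi\,Yy=-\int u\,\mathcal G\varphi\le0.
\]
Let $u_0\ge0$ be any local weak-$*$ limit point of the averages $\delta^{-1}\int_0^\delta u\,dy$. Since $\varphi$ is arbitrary, $u_0\,Yy\le0$, and so $u_0(Yy)_+=0$. This is \eqref{eq:absorbed}.

Since $u$ has mass at most $1$ at each time, Lemma \ref{lem:ext} and (I1) bound $f$ on compact sets, up to the wall and uniformly in $\mu$. Let $g$ be the solution corresponding to $\mu=\pi$. It is a product of an exponential in $t$ and a probability density. As $\Omega$ is connected, Lemma \ref{lem:chain} shows that $g>0$. Corollary \ref{cor:fixed} now gives \eqref{eq:dom}.

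Finally, write $\mu_sP_1=\lambda\pi+(\mu_s-\pi)P_1$. By \eqref{eq:dom}, the density of the last term with respect to $\pi$ is bounded on $K$ by $C\|\mu_s-\pi\|_{\rm TV}$. Its total mass is at most $\|\mu_s-\pi\|_{\rm TV}$ in absolute value. Normalising gives the second assertion.\qed

\section{Appendix}

\subsection*{Proof of Lemma \ref{lem:ext}}

If $G$ is a solution and $\Phi\in C^2$, then
\begin{equation}\label{eq:chainrule}
\Lop\Phi(G)=\Phi''(G)\,A\nabla_vG\cdot\nabla_vG.
\end{equation}
To see this, mollify $G$ in $(t,x)$, which commutes with $Y$. The mollifications $G_n$ converge to $G$ locally uniformly and locally in $L^2_{t,x}H^1_v$, while $YG_n\to YG$ locally in $L^2_{t,x}H^{-1}_v$. We may thus pass to the limit in $Y\Phi(G_n)=\Phi'(G_n)YG_n$ and insert the equation.

Take $G=f-g$ and $u=G_+$. Let $\Phi$ be as in \eqref{eq:sub}; we may assume that $\Phi(0)=0$. Apply \eqref{eq:chainrule} to $\Phi\circ\Phi_n$, where $\Phi_n$ is smooth and convex, vanishes on $(-\infty,0]$, and satisfies $\Phi_n'\uparrow\Ind_{(0,\infty)}$. Letting $n\to\infty$ gives \eqref{eq:sub} in $U\cap D$.

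Let $\chi$ be smooth and non-decreasing, equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$. Test \eqref{eq:sub} with $\varphi\,\chi(y/\delta)$, where $0\le\varphi\in C_c^\infty(U)$. The factor $\chi(y/\delta)$ does not depend on $v$, and $0\le u\le|f|$. So the only term in which this factor is differentiated is
\[
-\frac1\delta\int\Phi(u)\,\varphi\,\chi'(y/\delta)\,Yy\le\frac C\delta\int_{\operatorname{supp}\varphi\cap\{0<y<\delta\}}|f|\,(Yy)_-.
\]
It appears on the left of the inequality, and the bound tends to zero because $f$ is absorbed.

First take $\Phi(u)=u^2$ and $\varphi=\psi^2$. Young's inequality bounds $\int\psi^2\chi(y/\delta)|\nabla_vu|^2$ uniformly in $\delta$. Membership of $D$ does not depend on $v$, so the extension by zero has $\nabla_vu\in L^2_{\rm loc}(U)$. We may now let $\delta\to0$ for general $\Phi$ and $\varphi$, which gives \eqref{eq:sub} in $U$. The extension is lower semicontinuous because $D$ is open.\qed

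\subsection*{Proof of Lemma \ref{lem:chain}}

Replace $\dot x$ by $v_1$ on a short initial interval and by $v_2$ on a short final interval, and mollify. Then add a small bump to the velocity, to restore the final position. We obtain a smooth path with the required endpoints. Its acceleration is bounded in terms of $M$, and it stays at distance at least $1/(2M)$ from the boundary of $O\times B_{V+1/M}$.

Divide this path into steps of equal duration $\kappa_2^2r^2$. Over one step from a point $z$, it differs from free flight by $O(r^2)$ in velocity and $O(r^4)$ in position. If $r$ is small in terms of $M$, the step ends in $F_r^+(z)$. We apply (I3) at each step.\qed

\end{document}
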